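\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\tilde O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\load}{\operatorname{load}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\size}{\operatorname{size}}

\begin{document}
\title{\Large Subtree Isomorphism, Orthogonal Vectors,\\ and Matching in Implicit Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Orthogonal Vectors (OV) reduces to \emph{Subtree Isomorphism}. A reduction in the opposite direction has to deal with bipartite matching: comparing two trees means finding a maximum matching in a graph that is too large to write down, while an algorithm for OV only detects one edge.

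Our main result is that detecting one edge is enough. Suppose that adjacency in an $N$-vertex bipartite graph can be tested in constant time, and that $O(g^{2-\eps})$ time suffices to decide whether two given sets of $g$ vertices are joined by an edge. Then an \emph{exact} maximum matching can be found in randomized time $O(N^{2-\eps^2/201})$. We derive the following consequences.
\begin{itemize}
\item Subtree Isomorphism on rooted trees of height three has a truly subquadratic algorithm if and only if OV has one.
\item At every constant height, Subtree Isomorphism is equivalent to finding one embeddable pair in two lists of small trees.
\item Unconditionally, for every constant $c$, the exact Earth Mover's Distance between two sets of $n$ points in $\{0,1\}^{c\log n}$ can be computed in truly subquadratic time.
\end{itemize}
The matching algorithm is combinatorial, and its analysis is self-contained.
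\end{abstract}

\section{Introduction}

Given rooted, unordered trees $H$ and $G$, the \emph{Subtree Isomorphism} problem asks for an injection from $H$ to $G$ that sends the root to the root and children to children. We write $H\subseteq G$ if there is one. The classical algorithm of Edmonds and Matula~\cite{Mat78} compares every child of the root of $H$ with every child of the root of $G$, and then solves a bipartite matching problem. With an almost-linear time flow algorithm~\cite{CKL22}, this takes $n^{2+o(1)}$ time on trees with $n$ nodes.

Abboud, Backurs, Hansen, Vassilevska Williams and Zamir~\cite{ABHVZ} explained the quadratic bound by a reduction from \emph{Orthogonal Vectors} (OV): given two lists of $N$ vectors in $\{0,1\}^d$, is there an orthogonal pair with one vector from each list? They stated their lower bound under the Strong Exponential Time Hypothesis. That hypothesis was refuted in 2026 (see the accounts in~\cite{Fis26,CIMY26}), while to our knowledge the complexity of OV is still open. So the converse question has become pressing. Would a faster algorithm for OV give a faster algorithm for trees, or is the matching step a second source of hardness?

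The question is not specific to trees. Many dense graphs are given \emph{implicitly}: the vertices are vectors, points or strings, and the edges are the pairs that pass some test. Fine-grained complexity has concentrated on deciding whether such a graph has an edge. We show that computing a maximum matching is no harder, as far as truly subquadratic time is concerned.

\paragraph{Previous results.}
The reductions of~\cite{ABHVZ} apply to binary trees and to trees of height $O(\log\log n)$. Later work showed that Subtree Isomorphism is also hard under assumptions on branching programs and formulas~\cite{CGLRR,GHT}. We know of no reduction in the other direction for any OV-hard class of trees.

For matching in implicit graphs, three approaches are known. The first runs the Hopcroft--Karp algorithm~\cite{HK73} with a data structure for finding neighbors~\cite{EIK01}. It makes about $N^{1.5}$ queries, so it is subquadratic only if a query costs less than $\sqrt N$. The second covers the edges by bicliques of small total size~\cite{FM95,CCCK24}, but a fast detection algorithm does not supply such a cover. The third gives up exactness: Beretta, Cohen-Addad, Jayaram and Waingarten~\cite{BCJW25} reduce $(1+\eps)$-approximate Earth Mover's Distance to approximate closest pair. Approximation does not help with Subtree Isomorphism, where a single unmatched child changes the answer.

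\paragraph{Main results.}
All algorithms in this paper are randomized word-RAM algorithms with bounded error.

\begin{theorem}\label{thm:main}
Let $0<\eps\le1$, and let $\cG$ be a bipartite graph on $N$ vertices. Suppose that adjacency can be tested in $O(1)$ time, and that for any two sets of at most $g$ vertices we can decide in $O(g^{2-\eps})$ time whether an edge joins them. Then a maximum matching and a minimum vertex cover of $\cG$ can be found in $O(N^{2-\eps^2/201})$ time.
\end{theorem}

With adjacency tests alone, $\Omega(N^2)$ queries are needed even with randomization, as noted in~\cite{ABHVZ}. Theorem~\ref{thm:main} turns any polynomial saving for detection into a polynomial saving for matching. It makes no assumption on the structure of the graph or on how the detection algorithm works.

We call an algorithm for OV \emph{truly subquadratic} if it runs in time $O(N^{2-\eps}d^{C})$ for some constants $\eps,C>0$. The height of a tree is the number of edges on a longest root-to-leaf path.

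\begin{theorem}\label{thm:three}
Subtree Isomorphism on trees of height at most three can be solved in $O(n^{2-\eps})$ time for some $\eps>0$ if and only if OV has a truly subquadratic algorithm.
\end{theorem}

This is a case of a more general equivalence. In the problem \emph{Tree Pair}$(h)$ we are given two lists of $N$ trees, each of height at most $h$ and size at most $M$. We ask whether some tree of the first list is contained in some tree of the second. Here truly subquadratic means $O(N^{2-\eps}M^C)$.

\begin{theorem}\label{thm:height}
For every constant $h\ge1$, Subtree Isomorphism on trees of height at most $h+1$ can be solved in $O(n^{2-\eps})$ time for some $\eps>0$ if and only if Tree Pair$(h)$ has a truly subquadratic algorithm.
\end{theorem}

The reduction also gives new algorithms wherever fast detection is already known. The \emph{Earth Mover's Distance} (EMD) between two lists of $n$ points is the minimum total distance of a perfect matching between them.

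\begin{theorem}\label{thm:emd}
For every constant $c$ there is an $\eps>0$ such that the exact EMD between two lists of $n$ points in $\{0,1\}^{d}$, with $d\le c\log_2 n$ and the Hamming distance, can be computed in $O(n^{2-\eps})$ time.
\end{theorem}

A minimum-cost flow on the cube achieves this for $c<2$. We are not aware of an earlier algorithm that does so for every $c$. In higher dimensions, exact Euclidean EMD is OV-hard~\cite{Roh19}.

We do not settle whether Subtree Isomorphism has a truly subquadratic algorithm. Our equivalences are for constant height, and the saving in the exponent shrinks as the height grows. We do not know an analogue for unbounded height.

\paragraph{Techniques.}
A detection algorithm lets us find one augmenting path in truly subquadratic time. The difficulty is that we can afford only a small power of $N$ such searches, and there may be many more augmenting paths to find.

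Recent combinatorial algorithms for dense graphs take $N^{2+o(1)}$ time~\cite{CK24,BBST24,BBLST25}. The flow algorithms among them order the vertices so that augmenting paths rarely jump far in the order. An edge whose endpoints are $\delta$ positions apart then has to be examined only about $N/\delta$ times, an idea that was used earlier for decremental shortest paths~\cite{BGW20}. These algorithms read all the edges in order to build the order.

We make two observations. First, if an additive error of $\Delta$ is allowed, then every edge may be treated as having length at least $\Delta$. All access to the graph can then be organized as questions about blocks of at least $\Delta$ vertices, and on such blocks detection gives a polynomial saving. Second, the order itself can be built using only this kind of access, while listing a near-linear number of edges. We take $\Delta$ to be a small power of $N$ and remove the error with $\Delta$ single searches.

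Our construction follows the bottom-up expander hierarchy of Bernstein, Blikstad, Saranurak and Tu~\cite{BBST24}, and the use of shortcuts by Bernstein, Blikstad, Li, Saranurak and Tu~\cite{BBLST25}. It also uses multiplicative weights with decremental shortest paths~\cite{GK07,ES81,CK24}, and the cut-matching game of Khandekar, Rao and Vazirani~\cite{KRV09} in a directed form (compare~\cite{Lou10}). We prove the versions that we need.

\paragraph{Other related work.}
Listing edges by testing small blocks goes back to Vassilevska Williams and Williams~\cite{VW18}. Blikstad et al.~\cite{BBEMN22} showed that $\Ot(N)$ queries for the existence of an edge in a given set of pairs suffice for matching. Their queries can involve a constant fraction of the vertices, so this does not give a subquadratic running time.

\section{OV Lower Bounds}\label{sec:lb}

We begin with the easy directions. The first lemma is the pigeonhole construction of~\cite{ABHVZ}.

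\begin{lemma}\label{lem:pigeon}
Tree Pair$(h)$ reduces in time $O(NM^h)$ to Subtree Isomorphism on trees of height at most $h+1$.
\end{lemma}
\begin{proof}
The children of the root of $H$ are the trees of the first list. The children of the root of $G$ are the trees of the second list and $N-1$ complete $M$-ary trees of height $h$. Every tree of the first list fits into a complete tree, so one embeddable pair gives $H\subseteq G$. Conversely, any embedding sends at least one of the $N$ trees to a tree of the second list.
\end{proof}

\begin{lemma}\label{lem:two}
Tree Pair$(2)$ has a truly subquadratic algorithm if and only if OV has one.
\end{lemma}
\begin{proof}
Describe a tree of height at most two by the sorted sequence $a_1\ge a_2\ge\cdots$, where $a_i$ is the number of children of the $i$-th child of the root. One such tree is contained in another exactly when its set $\{(i,s):0\le s\le a_i\}$ is contained in the set of the other. Taking the indicator vectors of these sets in the first list, and their complements in the second, gives an OV instance of dimension $O(M^2)$.

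Conversely, map a vector $\alpha$ of the first list to the tree with values $2i+\alpha[i]$, for $i\in[d]$. Map a vector $\beta$ of the second list to the tree with values $2i+1-\beta[i]$. Both sequences increase with $i$, so containment means that $\alpha[i]+\beta[i]\le1$ for all $i$. The trees have size $O(d^2)$.
\end{proof}

Lemma~\ref{lem:pigeon} proves one direction of Theorem~\ref{thm:height}. By Lemma~\ref{lem:two}, Theorem~\ref{thm:three} is the case $h=2$ of Theorem~\ref{thm:height}.

\section{Algorithms}\label{sec:alg}

The notation $\Ot$ hides polylogarithmic factors. We perform polynomially many randomized steps, and each has a failure probability that can be made an arbitrarily small inverse polynomial. We therefore assume that they all succeed.

For the application to trees we need a flexible description of our access to a graph. An \emph{edge finder} has an integer parameter $g$, a parameter $\sigma$ with $1\le\sigma\le g$, and a known set of \emph{exceptional} vertices. The other vertices are \emph{ordinary}. The finder supports two operations.
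\begin{itemize}
\item It tests whether $(u,v)$ is an edge in $O(\sigma)$ time, and in $O(1)$ time if $u$ or $v$ is exceptional.
\item Given two sets of at most $g$ ordinary vertices, it decides in $O(g^2/\sigma)$ time whether an edge goes from the first to the second.
\end{itemize}
Logarithmic overheads in these operations will be harmless. For a set $X$ of vertices, let
\[
\mu(X)=|X|/\sigma+(\text{the number of exceptional vertices in }X).
\]
On a first reading one may assume that there are no exceptional vertices. Our goal is the following theorem.

\begin{theorem}\label{thm:general}
Let $\cG$ be a bipartite graph on a set $V$ of $N$ vertices. Suppose that it has two edge finders, with parameters $g_1,g_2\le N^{1/10}$ and measures $\mu_1,\mu_2$. For every constant $\eta>0$, any given matching can be augmented to a maximum matching in time
\[
O\big(N^{1+\eta}\mu_1(V)+N^{3/2+\eta}\big)+\Ot\big(g_1^{10}\,N\mu_2(V)\big).
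\]
The algorithm also finds the vertices that are reachable by alternating paths from the free left vertices.
\end{theorem}

Given a matching $\cM$, the \emph{residual graph} $\cD$ has all edges of $\cG$ directed from left to right, and a reversed copy of each edge of $\cM$. Its simple paths from free left vertices to free right vertices are the augmenting paths. The largest number of vertex-disjoint such paths equals the \emph{deficit} of $\cM$, which is the size of a maximum matching minus $|\cM|$. An edge finder for $\cG$ is also one for $\cD$ and for its reverse, because the matching edges at $g$ vertices can be inspected in $O(g)$ time.

\subsection{Finding one augmenting path}

The next lemma is the only place where the edge finder is used. Fix a finder for a directed graph $\cD$ on $N$ vertices.

\begin{lemma}\label{lem:tracker}
Let $\delta\ge g^{10}$, and let $I,J$ be sets of at most $\delta$ vertices. We can maintain a set $T$, initially $I$, under adaptive deletions, and report each $v\in J$ as soon as it has no in-neighbor in $T$. The total time is $\Ot(\delta\,\mu(I\cup J))$. In addition:
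\begin{enumerate}
\item[(a)] On request, an in-neighbor in $T$ of an unreported vertex is returned in $\Ot(\delta/\sigma)$ time.
\item[(b)] After initialization, for each $v\in J$ we either have a list of all its in-neighbors in $I$, or know that there are at least $\lfloor\delta/g^4\rfloor$ of them.
\end{enumerate}
\end{lemma}
\begin{proof}
Test all pairs in $I\times J$ that contain an exceptional vertex, and store the edges found. This takes $O(\delta\mu(I\cup J))$ time. Stored edges are kept in lists at both endpoints, so each costs $O(1)$ time to remove. It remains to handle the case that $I$ and $J$ are nonempty and all vertices are ordinary.

Let $\theta=\lfloor\delta/g^4\rfloor$. We hold a \emph{checkpoint} at the start and after every $\theta$ deletions, so there are $O(g^4)$ checkpoints. Every vertex of $J$ is initially \emph{heavy}. At a checkpoint, we estimate the number of in-neighbors in $T$ of each heavy vertex from $O((\delta/\theta)\log N)$ fresh random elements of $T$. If the estimate is at most $3\theta$, the vertex becomes \emph{light} for good. By the Chernoff bound, a vertex that becomes light has at most $4\theta$ in-neighbors in $T$, and one that stays heavy has at least $2\theta$. Sampling costs $\Ot(g^4\cdot g^4\sigma)\le\Ot(\delta/\sigma)$ per vertex, over all checkpoints.

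We then list the edges from $T$ to the $m$ vertices that have just become light. Split both sets into groups of at most $g$ vertices and apply the finder to every pair of groups. This takes $O((|I|+g)(m+g)/\sigma)$ time. The values $m$ sum to at most $|J|$, so the total over all checkpoints is $O(\delta|J|/\sigma+g^6|I|)$. Whenever a pair of groups contains an edge, we test all its vertex pairs in $O(g^2\sigma)$ time and store the edges. This happens at most $4\theta|J|$ times in all, at a total cost of $O(\delta|J|/\sigma)$.

A light vertex is handled by its list. A heavy vertex keeps at least $\theta$ in-neighbors until the next checkpoint, so it need not be reported. One of these in-neighbors can be found by sampling in $\Ot(g^4\sigma)$ time.
\end{proof}

\begin{lemma}\label{lem:search}
Let $N\ge g^{10}$ and $U\subseteq V$. Given positive vertex lengths and a set of sources, we can compute shortest paths from the sources in $\cD[U]$ in $\Ot(N\mu(U))$ time.
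\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:tracker} to the reverse graph with $I=J=U$ and $\delta=N$, and let $T$ be the set of vertices not yet reached. Run Dijkstra's algorithm. When $u$ leaves the queue, request its out-neighbors in $T$ one at a time, deleting each from $T$. Since the lengths are on the vertices, the first distance assigned to a vertex is final. There are at most $|U|$ requests.
\end{proof}

\subsection{Finding many paths with a hierarchy}\label{sec:route}

Let $\Delta=g^{10}\le N$. Fix a small constant $\gamma>0$ and set
\[
K=\lceil N^\gamma\rceil,\qquad L=\lceil1/\gamma\rceil,\qquad r=2K^5,\qquad \Lambda=rK^4,\qquad W=N\Lambda .
\]
We assume that $N$ is large enough for $K$ to exceed the factors below that are polylogarithmic in $N$ or depend only on $L$. The exponent in $K^{O(1)}$ is always an absolute constant.

A \emph{hierarchy of depth $j\le L$} consists of vertex sets $B_0=V,B_1,\dots,B_j$ and partitions $\cP_0,\dots,\cP_{j-1}$ of $V$. The parts of each partition are linearly ordered, and we require:
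\begin{quote}
(H1) Every edge from a later part to an earlier part of $\cP_i$ has an endpoint in $B_{i+1}$.
\end{quote}
Neither the sets nor the partitions need to be nested.

A \emph{jump of level $i$} is an ordered pair of distinct vertices of $B_i$ in the same part of $\cP_i$. A \emph{route} is a sequence of vertices in which every step is an edge or a jump of a specified level. A route $P$ puts a \emph{load} on each vertex $v$, written $\load_P(v)$: one unit for each visit to $v$, and $r$ more units for each jump that starts or ends at $v$. For vertex lengths $\ell$, the \emph{length} of $P$ is $\ell(P)=\sum_v\load_P(v)\ell(v)$. Section~\ref{sec:build} will ensure that jumps can be replaced by real paths.

Sort the vertices by their part in $\cP_{j-1}$, breaking ties by $\cP_{j-2}$, then by $\cP_{j-3}$, and so on. Let $\tau(v)\in[N]$ be the position of $v$. An \emph{$i$-cell} is a maximal set of vertices that share a part in each of $\cP_i,\dots,\cP_{j-1}$. Cells are intervals in the order $\tau$, and the only $j$-cell is $V$. A route is \emph{local} if each of its jumps of level $i$ stays within an $i$-cell. Let $\spn(P)$ be the sum of $|\tau(u)-\tau(v)|$ over the edges $(u,v)$ of $P$.

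\begin{lemma}\label{lem:short}
For all nonnegative lengths $\ell$ and every simple path $P$, there is a local route $P'$ on a subset of the vertices of $P$, with the same endpoints, such that
\[
\ell(P')\le(j+1)\,\ell(P)\qquad\text{and}\qquad \spn(P')\le(10jr+1)N+4N|P\cap B_j|.
\]
\end{lemma}
\begin{proof}
Consider each $i<j$ and each $i$-cell $X$ in turn. Suppose that the current route contains more than $2r$ vertices of $B_i\cap X$. Let $a$ have the smallest length among the first $r$ of them, and let $b$ have the smallest length among the last $r$. Replace the portion from $a$ to $b$ by a jump of level $i$. This adds at most $r\ell(a)+r\ell(b)$, which is at most the total length of the vertices of $P$ in $X$. So each level adds at most $\ell(P)$. The final route $P'$ has at most $2r$ vertices of $B_i\cap X$ for every $i<j$ and every $i$-cell $X$.

We bound the total distance that $P'$ moves backward in $\tau$. There is at most one jump for each $i$-cell, so jumps contribute at most $N$ per level. For a backward edge, take the least $i$ such that both endpoints lie in one $i$-cell $X$. One endpoint is in $B_i$. This is trivial for $i=0$, and for $i>0$ it is (H1) for $\cP_{i-1}$. The edge moves less than $|X|$, and we charge it to that endpoint. A vertex is charged at most twice. So each $i<j$ contributes at most $4rN$, and $i=j$ contributes at most $2N|P\cap B_j|$.

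The backward distance is thus at most $5jrN+2N|P\cap B_j|$. The forward distance exceeds it by at most $N$.
\end{proof}

The next lemma is our main subroutine. It routes sources to sinks, and separates those that remain by a small cut.

\begin{lemma}\label{lem:route}
Suppose that we have a hierarchy of depth $j$ and a set $U\subseteq V$, and that each vertex of $U$ holds at most $r$ sources and at most $r$ sinks. In time $K^{O(1)}N\mu(U)$ we can find some number $p$ of routes inside $U$, joining distinct sources to distinct sinks, and a partition $U=X\cup C\cup Y$, such that:
\begin{enumerate}
\item[(a)] The total load on each vertex is at most $\Lambda(\log_2W+2)$.
\item[(b)] No edge goes from $X$ to $Y$, no unused source is in $Y$, and no unused sink is in $X$.
\item[(c)] $|C|\le16(L+1)\big(p+|B_j\cap U|+\Delta|U|/N\big)/\Lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
We add routes one at a time. Let $\load(v)$ be the current total load on $v$, and put
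\[
\ell(v)=\Delta\cdot2^{\lfloor\load(v)/\Lambda\rfloor}.
\]
Each new route goes from an unused source to an unused sink, repeats no vertex, and has length at most $W$. It adds at most $2r+1\le\Lambda$ to any load, and it avoids the vertices with $\ell(v)>W$. This gives (a).

Call a route \emph{admissible} if it is local, lies in $U$, starts at an unused source, and its \emph{value} $\ell(P)+2\spn(P)$ is at most $W$.

\begin{claim}\label{cl:labels}
In total time $K^{O(1)}N\mu(U)$, we can keep adding routes until no admissible route ends at an unused sink.
\end{claim}
\begin{proof}
Use the scales $\delta=\Delta,2\Delta,4\Delta,\dots$, up to the first one that is at least $N$. At scale $\delta$, cut the order $\tau$ into intervals of length $\delta$. The \emph{blocks} are their nonempty intersections with $U$. Two blocks are \emph{near} if their intervals are equal or consecutive.

Every $v\in U$ has a label $\phi(v)$, initially $0$, which is a multiple of $\Delta$ in $[0,W]$ or is $\infty$. Labels only increase. For every scale $\delta$, every ordered pair $I,J$ of near blocks, and every multiple $k\in[0,W]$ of $\delta$, we run Lemma~\ref{lem:tracker} with $T=\{u\in I:\phi(u)\le k\}$. A vertex $v$ receives the following \emph{offers}:
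\begin{itemize}
\item $0$, if $v$ holds an unused source;
\item $k$, for each structure with threshold $k$ that has $v\in J$ and has not reported $v$;
\item $\phi(u)+r\ell(u)+r\ell(v)$, whenever $u,v\in B_i\cap U$ lie in the same $i$-cell and $i<j$.
\end{itemize}
Let $\psi(v)$ be $\ell(v)$ plus the smallest offer, or $\infty$ if there is no offer. While some $v$ has $\phi(v)<\psi(v)$, we raise $\phi(v)$ by $\Delta$, and replace it by $\infty$ if it exceeds $W$.

We maintain the invariant that $\phi(v)$ is at most the value of every admissible route $P$ that ends at $v$. Increasing lengths and using up sources preserve this. For a raise, it suffices to show that $\psi(v)$ is at most the value of $P$, because finite values of $\phi$ and $\psi$ are multiples of $\Delta$. If $P$ is a single vertex, use the first kind of offer. If it ends with a jump, use the third kind and the invariant at the previous vertex. If it ends with an edge $(u,v)$, take the least scale $\delta$ at which $u$ and $v$ are in near blocks, and let $k$ be $\phi(u)$ rounded up to a multiple of $\delta$. When $\delta=\Delta$ we have $k=\phi(u)$. Otherwise $\delta\le2|\tau(u)-\tau(v)|$. In both cases $k+\ell(v)$ is at most the value of $P$, and $k$ is an offer.

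Once no label can be raised, suppose that an unused sink has a finite label. We follow smallest offers back from it, using Lemma~\ref{lem:tracker}(a) to find the edges. At each step the label drops by at least the length that the step contributes. So we reach an unused source along a route of length at most $W$ that repeats no vertex. We add this route and resume raising labels. If all unused sinks have infinite labels, we stop, and the invariant gives the claim.

It remains to bound the time. For one scale and one threshold, the structures cost $\Ot(\delta\mu(U))$ together. There are $O(W/\delta)$ thresholds at that scale, so all structures cost $\Ot(W\mu(U))$. There are $O(|U|W/\Delta)$ raises, and each causes $O(\log N)$ deletions. For the third kind of offer, keep the values $\phi(u)+r\ell(u)$ in one heap for each level and cell. The minimum of a heap changes $O(W/\Delta)$ times before it exceeds $W$, and each time we recheck the members of that heap. Since $\Delta\ge\sigma$, this is all within $\Ot(W\mu(U))$. Finally, by (a) the routes have $\Ot(\Lambda|U|)$ steps in total, and each step is traced in $\Ot(N/\sigma)$ time.
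\end{proof}

Consider the potential $\sum_{v\in U}\Delta2^{\load(v)/\Lambda}$. Since $2^x-1\le x$ for $x\in[0,1]$, a new route $P$ increases it by at most $2\ell(P)/\Lambda\le2W/\Lambda$. So the final lengths satisfy
\begin{equation}\label{eq:volume}
\sum_{v\in U}\ell(v)\le\Delta|U|+2pW/\Lambda .
\end{equation}
Define $\ell'(v)=(L+1)\ell(v)$, plus $8N$ if $v\in B_j$. Let $P$ be a simple path in $\cD[U]$ from an unused source to an unused sink. The route that Lemma~\ref{lem:short} gives for $P$ has value at most $\ell'(P)+2(10Lr+1)N\le\ell'(P)+W/2$. It is not admissible, so $\ell'(P)>W/2$.

Use Lemma~\ref{lem:search} to compute the $\ell'$-distance $\dist(v)$ in $\cD[U]$ from the unused sources, counting both endpoints. For $\rho\in(0,W/2]$, let
\[
X=\{v\in U:\dist(v)<\rho\},\qquad Y=\{v\in U:\dist(v)-\ell'(v)\ge\rho\},\qquad C=U\setminus(X\cup Y).
\]
Every such $\rho$ satisfies (b). A vertex $v$ is in $C$ for an interval of values $\rho$ of length at most $\ell'(v)$. So the best $\rho$, which we find by sorting, has $|C|\le2\sum_{v\in U}\ell'(v)/W$. Together with \eqref{eq:volume} and $W=N\Lambda$, this gives (c).
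\end{proof}

\subsection{Building the hierarchy}\label{sec:build}

An edge is \emph{discovered} if it lies on a route returned by some call to Lemma~\ref{lem:route}. We now add one level to a hierarchy. The load of a weighted family of routes is the weighted sum of their loads.

\begin{lemma}\label{lem:build}
In time $K^{O(1)}N\mu(V)$, a hierarchy of depth $j<L$ can be extended to depth $j+1$, discovering $K^{O(1)}N$ edges, so that $|B_{j+1}|\le\max\{|B_j|,\Delta\}/K$ and the following holds.
\begin{quote}
\emph{(H2)} Take any nonnegatively weighted family of jumps of level $j$ with total weight at most $1$ at each vertex. Each jump can be replaced by routes with the same endpoints and the same total weight, so that the new routes use only discovered edges and jumps of levels below $j$, and together put load at most $r$ on each vertex.
\end{quote}
\end{lemma}
\begin{proof}
We process sets $U$ recursively, starting with $U=V$. Call the vertices of $B_j\cap U$ \emph{terminals}, and let $b$ be their number. If $b\le1$, we make $U$ a part of $\cP_j$, unless it is empty. Otherwise we make $r$ \emph{copies} of each terminal and play the following game on the $q=br$ copies, for $t=\Theta(\log^2N)$ rounds.

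\paragraph{The game.}
Each round produces a permutation $\pi$ of the copies. These permutations define a random walk: in each round, a walker at $a$ stays there with probability $1/2$ and moves to $\pi(a)$ otherwise. Let $A[v,u]$ be the probability that a walker starting at $u$ is at $v$ after the rounds played so far. The matrix $A$ is doubly stochastic.

In a new round, choose a uniformly random $z\in\{-1,1\}^q$ and compute $Az$ by applying the earlier rounds in turn. Split the copies into two equal halves at the median of $Az$. Call Lemma~\ref{lem:route} on $U$ twice, once from each half to the other.

\emph{Case 1: some call leaves more than $q/K^2$ sources unused.} The game ends. We take the partition $X,C,Y$ from that call, add $C$ to $B_{j+1}$, and recurse on $X$ and $Y$. We order the parts of $Y$ first, then the vertices of $C$ as singleton parts, and then the parts of $X$.

\emph{Case 2: otherwise.} In each call, pair the unused sources arbitrarily with the unused sinks, and call these pairs \emph{fake}. The routed pairs and the fake pairs form the permutation $\pi$ of this round. It exchanges the two halves.

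\begin{claim}\label{cl:mix}
If all $t$ rounds are completed, then every entry of $A$ is at least $1/q-1/q^2$, except with inverse polynomial probability.
\end{claim}
\begin{proof}
Let $Q_a$ be row $a$ of $A$ with $1/q$ subtracted from each entry, and let $\Psi=\sum_a\|Q_a\|^2$. Initially $\Psi\le q$. A round replaces $Q_{\pi(a)}$ by $(Q_{\pi(a)}+Q_a)/2$, so it decreases $\Psi$ by $\frac14\sum_a\|Q_a-Q_{\pi(a)}\|^2$.

Put $y_a=\langle Q_a,z\rangle$. The vector $y$ has sum zero and differs from $Az$ by a constant vector. Since $\pi$ crosses a median $m$ of $y$,
\[
\sum_a(y_a-y_{\pi(a)})^2\ge\sum_a(y_a-m)^2\ge\|y\|^2 .
\]
By Hoeffding's inequality, with high probability $(y_a-y_{a'})^2\le O(\log N)\|Q_a-Q_{a'}\|^2$ for all pairs $a,a'$. Also $\mathbb E\|y\|^2=\Psi$ and $\mathbb E\|y\|^4\le3\Psi^2$. By the Paley--Zygmund inequality, $\|y\|^2\ge\Psi/2$ with probability at least $1/12$.

So with probability at least $1/13$, whatever happened before, the choice of $z$ forces the round to end the game or to multiply $\Psi$ by $1-\Omega(1/\log N)$. As $\Psi$ never increases, $t$ rounds bring it below $q^{-4}$ with high probability.
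\end{proof}

Suppose that the game is completed. It has $f\le2tq/K^2$ fake pairs. Start one unit of mass at every copy and run the walk. Each pair $(a,\pi(a))$ of each round carries mass exactly $1/2$, so the walks that use a fake pair have total mass at most $f/2$.

Call a copy \emph{good} if such walks starting at it have mass at most $1/8$, and such walks ending at it have mass at most $1/8$. We compute these masses in one forward and one backward pass over the rounds. At most $8f$ copies are not good. Call a terminal \emph{good} if at least half of its copies are good. At most $16f/r\le32tb/K^2$ terminals are not good. We add them to $B_{j+1}$ as singleton parts, and the rest of $U$ becomes one part of $\cP_j$.

\paragraph{Size and time.}
Property (H1) follows from Lemma~\ref{lem:route}(b) and the order of the parts. In Case 1, more than $b/K^2$ terminals hold an unused source, and more than $b/K^2$ hold an unused sink. So each of $X$ and $Y$ has at most $(1-K^{-2})b$ terminals, and the recursion has depth $O(K^2\log N)$.

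The sets $U$ at one depth are disjoint. This gives the bound on the time and, with Lemma~\ref{lem:route}(a), the bound on the number of discovered edges. Since $p\le br/2$ in every call, Lemma~\ref{lem:route}(c) shows that the cuts at one depth have $O(L)(|B_j|+\Delta)/K^4$ vertices in total. Summing over the depths and adding the terminals that are not good, we get
\[
|B_{j+1}|\le\Ot\big((|B_j|+\Delta)/K^2\big)\le\max\{|B_j|,\Delta\}/K .
\]

\paragraph{Replacing jumps.}
Both ends of a jump of level $j$ are good terminals of the same completed game. Spread the weight of the jump uniformly over the pairs $(u,v)$ of good copies of its two ends. Each copy then sends at most $2/r$ and receives at most $2/r$.

Let $A'$ be defined like $A$, but counting only walks without fake pairs. For good copies $u,v$ and any copy $w$, put $m_w=\min\{A'[w,u],A'[v,w]\}$. By Claim~\ref{cl:mix},
\[
\sum_w m_w\ge1-\frac1q-\frac18-\frac18\ge\frac12 .
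\]
Send a fraction $m_w/\sum_{w'}m_{w'}\le2m_w$ of the weight of $(u,v)$ from $u$ to $w$, and then from $w$ to $v$. On both legs, use the walks without fake pairs in proportion to their probabilities. Over all $(u,v)$, the first legs put weight at most $2\cdot(2/r)\cdot(1/2)$ on each pair of each round, and so do the second legs.

Replace each pair by its route. The $2t$ calls of this game then put load at most
\[
(4/r)\cdot2t\cdot\Lambda(\log_2W+2)=\Ot(K^4)\le r
\]
on each vertex of $U$, and no load elsewhere. Different completed games have disjoint sets $U$, so (H2) holds.
\end{proof}

\subsection{An algorithm for maximum matching}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We first use the first finder, with $\Delta=g_1^{10}$, and repeat the following \emph{phase}.
\begin{enumerate}
\item Build a hierarchy of depth $L$ for the residual graph of $\cM$, by applying Lemma~\ref{lem:build} $L$ times. Since $K^L\ge N$, we get $|B_L|\le\Delta$.
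\item Call Lemma~\ref{lem:route} with $U=V$, with $r$ sources at each free left vertex and $r$ sinks at each free right vertex.
\item Take the explicit graph formed by $\cM$ and the edges discovered in this phase. Augment $\cM$ to a maximum matching of this graph with the Hopcroft--Karp algorithm~\cite{HK73}, which takes $O(m\sqrt N)$ time on $m\ge N$ edges.
\end{enumerate}
A phase takes $K^{O(1)}(N\mu_1(V)+N^{3/2})$ time.

\begin{claim}
If the deficit is $F\ge\Delta$, then a phase increases $|\cM|$ by at least $F/K^5$.
\end{claim}
\begin{proof}
Let step 2 return $p$ routes and the cut $C$. At most $2p/r$ free vertices have all their sources or all their sinks used. By Lemma~\ref{lem:route}(b), every augmenting path meets $C$ or one of these vertices. By Lemma~\ref{lem:route}(c),
\[
F\le|C|+2p/r\le16(L+1)(p+2\Delta)/\Lambda+2p/r\le3p/r+\Delta/2 .
\]
Hence $p\ge rF/6$.

We now eliminate the jumps from these routes, from level $L-1$ down to level $0$. If a weighted family of routes has load at most $\lambda$ everywhere, then its jumps have weight at most $\lambda/r$ at each vertex. By (H2), scaled by $\lambda/r$, we can remove the jumps of the highest remaining level while adding load at most $\lambda$. So the maximum load at most doubles with each level.

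We end with a flow of value $p$ on discovered edges, with load at most $2^L\Lambda(\log_2W+2)$ on each vertex. Scaling it to unit vertex capacities leaves value at least
\[
\frac{F}{6\cdot2^LK^4(\log_2W+2)}\ge\frac F{K^5}.
\]
By the integrality of maximum flows, the discovered edges contain at least this many vertex-disjoint augmenting paths. Step 3 therefore gains at least this much.
\end{proof}

After $O(K^5\log N)$ phases the deficit is below $\Delta$. We choose $\gamma$ so small that these phases take $O(N^{1+\eta}\mu_1(V)+N^{3/2+\eta})$ time. We then switch to the second finder, and find augmenting paths one at a time by Lemma~\ref{lem:search}. There are at most $\Delta$ searches. The last one finds no augmenting path, and it returns the reachable vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use two finders without exceptional vertices, with $g_1=\lfloor N^{\eps/200}\rfloor$, $g_2=\lfloor N^{1/10}\rfloor$ and $\sigma_i=g_i^\eps$. Theorem~\ref{thm:general} takes time
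\[
O\big(N^{2-\eps^2/200+\eta}+N^{3/2+\eta}\big)+\Ot\big(N^{2-\eps/20}\big),
\]
which is $O(N^{2-\eps^2/201})$ for small $\eta$. By K\H{o}nig's theorem, the unreachable left vertices and the reachable right vertices form a minimum vertex cover.
\end{proof}

\subsection{An algorithm for trees of any constant height}

We prove the remaining direction of Theorem~\ref{thm:height}. Assume that Tree Pair$(h)$ can be solved in $O(N^{2-\eps}M^C)$ time, where $0<\eps\le1\le C$. Let $H$ and $G$ have height at most $h+1$ and $n$ nodes together. Write $H_u$ and $G_v$ for the subtrees rooted at $u$ and $v$. Then $H_u\subseteq G_v$ if and only if the children of $u$ can all be matched to distinct children of $v$ whose subtrees contain theirs.

Let $\mathcal T(t,M)$ be the table that records whether $H_u\subseteq G_v$, for all pairs $u,v$ at depth $t$ with $\max\{|H_u|,|G_v|\}>M$. Subtrees at the same depth are disjoint, so this table has $O(n^2/M)$ entries. The answer for the two roots is in $\mathcal T(0,\sqrt n)$ when $n$ is large. It is therefore enough to prove the following lemma.

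\begin{lemma}
For every depth $t$ and every constant $x\in(0,1)$, the table $\mathcal T(t,n^x)$ can be computed in truly subquadratic time.
\end{lemma}
\begin{proof}
We use downward induction on $t$. For $t=h+1$ the table is empty. For $t\le h$, set
\[
g_2=\lceil n^{x/100}\rceil,\quad R=g_2^{10},\quad M_2=g_2^{\eps/(2C)},\quad g_1=\lfloor M_2^{1/20}\rfloor,\quad M_1=g_1^{\eps/(2C)}.
\]
Since $M_1\ge n^{x'}$ for a constant $x'>0$, we can compute $\mathcal T(t+1,M_1)$ by induction.

Consider the bipartite containment graph on the nodes at depth $t+1$. Their subtrees have height at most $h$. For $i=1,2$ this graph has an edge finder with parameters $g_i$ and $\sigma_i=g_i^{\eps/2}$, in which a node is exceptional if its subtree has more than $M_i$ nodes. Indeed, pairs with an exceptional node are looked up in the table. On ordinary nodes, the Tree Pair algorithm tests one pair in $O(M_i^C)=O(\sigma_i)$ time, and two sets of $g_i$ nodes in $O(g_i^2/\sigma_i)$ time.

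Let $\size(X)$ be the total size of the subtrees of the nodes in $X$. Since $\sigma_i\ge M_i$, we have $\mu_i(X)\le2\size(X)/M_i$. We also have $g_1^{10}\le\sqrt{M_2}$ and $M_1\le\sqrt{M_2}\le\sqrt R$. So, for small $\eta$, Theorem~\ref{thm:general} finds a maximum matching on any set $X$ of at least $R$ nodes in time
\begin{equation}\label{eq:call}
\Ot\big(|X|\size(X)/\sqrt{M_1}\big).
\end{equation}

Now consider the $O(n^{2-x})$ entries $(u,v)$ of $\mathcal T(t,n^x)$. Let $u$ have $k$ children and $v$ have $m$ children. If $k>m$, the answer is no. Otherwise there are three cases.
\begin{itemize}
\item[$(i)$] $m\le R^2$. Test all pairs of children and run Hopcroft--Karp. This takes $\Ot(R^5)$ time per entry, and $\Ot(n^{2-x/2})$ in total.

\item[$(ii)$] $m>R^2$ and $k\le R$. We share work among all entries with the same $v$. Let $I$ be the set of children of $v$. Split all the nodes of $H$ at depth $t+1$ into $O(n/m)$ sets $J$ of size at most $m$. Apply Lemma~\ref{lem:tracker}(b) to each pair $I,J$, with the second finder and $\delta=m$. This costs $\Ot(n|G_v|/M_2)$, and so $\Ot(n^2/M_2)$ over all $v$.

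For each child of $u$, we now have either its list of neighbors in $I$ or a guarantee that it has at least $\lfloor m/g_2^4\rfloor\ge k$ of them. Children with at least $k$ neighbors can always be matched last, so we discard them. The remaining graph has at most $R^2$ edges, and takes $O(R^3)$ time per entry.

\item[$(iii)$] $m>R^2$ and $k>R$. Sort the children of $v$ by increasing subtree size, and split them into groups of $k$, the last of which may be smaller. Process the groups in order, retaining a set $Z$ of at most $k$ children of $v$. For each group, compute a maximum matching between the children of $u$ and the union of $Z$ with the group. Then replace $Z$ by the children of $v$ that are matched. The matchable subsets of children of $v$ form a matroid, and $Z$ is always a basis of the children seen so far. So the last matching is maximum.

Each call involves between $k$ and $3k$ nodes, and there are $O(m/k)$ calls. Because of the sorting, $\size(Z)$ is at most the size of the current group, except possibly in the last call. By \eqref{eq:call}, the entry costs
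\[
\Ot\big((m|H_u|+k|G_v|)/\sqrt{M_1}\big)\le\Ot\big(|H_u||G_v|/\sqrt{M_1}\big).
\]
The sum over all entries is $\Ot(n^2/\sqrt{M_1})$.
\end{itemize}
All three totals are truly subquadratic.
\end{proof}

This completes the proofs of Theorems~\ref{thm:three} and~\ref{thm:height}.

\subsection{An algorithm for Earth Mover's Distance}

We use a theorem of Alman and Williams~\cite{AW15}. For every constant $c'$ there is an $\eps'>0$ such that a closest pair between two sets of $g$ points in $\{0,1\}^{c'\log g}$ can be found in randomized time $O(g^{2-\eps'})$.

\begin{proof}[Proof of Theorem~\ref{thm:emd}]
We run the Hungarian method. Give a pair $(a,b)$ the weight $w(a,b)=d+1-\|a-b\|_1$. The weights are positive, so a matching of maximum weight is perfect and has minimum total distance.

Maintain integers $y\ge0$ with $y(a)+y(b)\ge w(a,b)$ for all pairs, and call a pair \emph{tight} if equality holds. Start with the empty matching, with $y=d+1$ on the left, and with $y=0$ on the right. Repeat the following $d+1$ times. Augment the matching to a maximum matching of the tight pairs, and find the vertices reachable by alternating paths from the free left vertices. Decrease $y$ by one at the reachable left vertices, and increase it by one at the reachable right vertices.

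No tight pair joins a reachable left vertex to an unreachable right vertex, so the inequalities are preserved. The two ends of a matched pair are both reachable or both unreachable, so it stays tight. Free right vertices are never reachable, free left vertices always are, and matched vertices stay matched. At the end, therefore, $y=0$ at all free vertices. The matching then has weight $\sum y$, and is optimal.

It remains to detect tight pairs. All values of $y$ lie in $[0,d+1]$. Append two fields of $d+1$ bits to every point. A left point stores $y(a)$ in unary in the first field, and a right point stores $y(b)$ in unary in the second. The other field is zero. The distance between two extended points is $\|a-b\|_1+y(a)+y(b)$. This is at least $d+1$, with equality exactly for tight pairs. So two sets contain a tight pair if and only if their closest pair is at distance $d+1$.

When $g$ is a fixed positive power of $n$, the dimension is $O(\log g)$. The theorem of Alman and Williams then gives an edge finder in which $\sigma$ is also a positive power of $n$. Take $g_2=\lfloor n^{1/10}\rfloor$ and $g_1=\lfloor\sigma_2^{1/20}\rfloor$. By Theorem~\ref{thm:general}, with $\eta$ small enough, each of the $O(\log n)$ iterations takes truly subquadratic time.
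\end{proof}

\end{document}
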